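\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Universal bounds for higher-order parabolic problems]{Universal bounds, blow-up rates and Liouville theorems for higher-order parabolic Dirichlet problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic problem $u_t+Lu=f(x,t,u)$ on $\Omega\times(0,T)$ with Dirichlet boundary conditions. The operator $L$ has order $2m$, and its principal symbol is the $m$-th power of a positive definite quadratic form. The nonlinearity behaves like a positive multiple of $|u|^q$ for large $|u|$. In the whole subcritical range $q>1$, $(N-2m)q<N+2m$, we prove that all solutions, of any sign, satisfy
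$$\|u(t)\|_\infty\le C\big(1+t^{-1/(q-1)}+(T-t)^{-1/(q-1)}\big)$$
with $C$ independent of $u$ and $T$. In particular blow-up is always of type~I. The estimate rests on a new Liouville theorem: the equation $u_t+(-\Delta)^mu=|u|^q$ has no nontrivial solution on $\R^N\times\R$, and none on $\R^N_+\times\R$ with Dirichlet conditions. The proof uses neither a maximum principle nor a monotonicity formula. For the odd nonlinearity $|u|^{q-1}u$ we prove type~I blow-up for every $m$ when $(N-2)q<N+2$, which covers all $q>1$ in one and two space dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Solutions of superlinear parabolic equations can become unbounded in finite time, and the analysis of such a singularity usually starts from a bound on its rate. This paper provides such bounds for problems of order $2m$ of the form
\begin{equation}\label{basic}
\begin{aligned}
&u_t+Lu=f(x,t,u)&&\text{in }\Omega\times(0,T),\\
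&u=\partial_\nu u=\ldots=\partial_\nu^{m-1}u=0&&\text{on }\partial\Omega\times(0,T).
\end{aligned}
\end{equation}
The set $\Omega$ is a bounded domain of class $C^{2m}$, the space $\R^N$, or the half-space $\R^N_+=\{x_1>0\}$. The operator $L=\sum_{|\alpha|\le 2m}c_\alpha(x,t)\partial^\alpha$ has coefficients in $L^\infty(\Omega\times\R)$ and principal symbol
$$
(-1)^m\sum_{|\alpha|=2m}c_\alpha(x,t)\xi^\alpha=\Big(\sum_{i,j=1}^Na_{ij}(x,t)\xi_i\xi_j\Big)^m,
$$
where the symmetric matrix $(a_{ij})$ is bounded, uniformly continuous and uniformly positive definite. The function $f$ is continuous on $\overline\Omega\times\R\times\R$ and bounded when its last argument is bounded. By a solution we mean a function which belongs, locally in $\overline\Omega\times(0,T)$, to the parabolic Sobolev space $W^{2m,1}_p$ for every $p<\infty$. No initial condition and no growth condition is imposed. Our main result reads as follows.

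\begin{theorem}\label{main}
Let $m,N\in\N$ and
\begin{equation}\label{subcritical}
q>1,\qquad (N-2m)q<N+2m.
\end{equation}
Assume that, uniformly in $(x,t)$,
\begin{equation}\label{asymptotic}
\lim_{s\to+\infty}\frac{f(x,t,s)}{s^q}=h(x,t),\qquad
\lim_{s\to-\infty}\frac{f(x,t,s)}{|s|^q}=k(x,t),
\end{equation}
where $h,k$ are bounded and uniformly continuous with positive infimum. Then there is a constant $C=C(\Omega,L,f)$ such that for every $T\in(0,\infty]$ every solution of \eqref{basic} satisfies
\begin{equation}\label{universal}
\|u(\cdot,t)\|_\infty\le C\Big(1+t^{-\frac1{q-1}}+(T-t)^{-\frac1{q-1}}\Big)\qquad\text{for }0<t<T.
\end{equation}
\end{theorem}

\begin{remark}\label{rem}
(i) Thus every blow-up is of type I, that is, it is no faster than for the equation $u'=u^q$. All global solutions obey one and the same bound for $t\ge1$.

(ii) For $u_t+(-\Delta)^mu=|u|^q$ on $\R^N$ or $\R^N_+$, scaling removes the term $1$ from \eqref{universal}. Hence all global solutions decay at least like $t^{-1/(q-1)}$.

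(iii) Condition \eqref{subcritical} is optimal. If $N>2m$ and $q\ge\frac{N+2m}{N-2m}$, then $(-\Delta)^mu=u^q$ has a positive solution on $\R^N$, see \cite{NNPY}. Its rescalings violate \eqref{universal}.
\end{remark}

For stationary solutions on bounded domains, \eqref{universal} is the a priori bound of Reichel and Weth \cite{RW1}, whose structural hypotheses we have adopted. They used such bounds in \cite{RW2} to solve non-variational elliptic problems. In the parabolic setting one obtains periodic solutions.

\begin{corollary}\label{periodic}
In addition to the hypotheses of Theorem~\ref{main}, let $\Omega$ be bounded, let $L$ and $f$ be $\omega$-periodic in $t$, and let $f(x,t,s)=o(|s|)$ uniformly as $s\to0$. Suppose that the Dirichlet problem for $u_t+Lu=0$ has no nontrivial $\omega$-periodic solution. Then the Dirichlet problem for $u_t+Lu=f(x,t,u)$ has a nontrivial $\omega$-periodic solution.
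\end{corollary}

For $m=1$ these questions have a long history. Type I blow-up in $\R^N$ and in convex domains was proved by Giga and Kohn \cite{GK} for positive solutions, and by Giga, Matsui and Sasayama \cite{GMS1,GMS2} for sign-changing solutions of $u_t-\Delta u=|u|^{q-1}u$. Non-convex domains were treated by Miura, Takahashi and Zhanpeisov \cite{MTZ}. Pol\'a\v cik, Quittner and Souplet \cite{PQS2} reduced the universal estimate \eqref{universal} for positive solutions to a parabolic Liouville theorem. That theorem was proved by Bidaut-V\'eron \cite{BV} for $q<N(N+2)/(N-1)^2$, by Quittner \cite{Q1} for $(N-2)q<N$, and finally by Quittner \cite{Q2} for all subcritical $q$.

For $m\ge2$ the main tools of these works are missing. The heat kernel changes sign, so there is no comparison principle, and no counterpart of the monotone Giga--Kohn energy is known. The Fujita exponent $1+\frac{2m}N$ is discussed by Galaktionov and Pohozaev \cite{GP}. Particular blow-up patterns were studied by Budd, Galaktionov and Williams \cite{BGW}, Galaktionov \cite{Gal}, and Ghoul, Nguyen and Zaag \cite{GNZ}. The closest result to Theorem~\ref{main} that we know is due to Pan and Xing \cite{PX}. They derived the type~I rate for the Cauchy problem with nonlinearity $|u|^q$ from Fujita-type theorems, hence for $q\le1+\frac{2m}{N}$. We are not aware of an earlier upper bound for general solutions beyond this exponent.

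The scaling method of Gidas and Spruck \cite{GS} leads from \eqref{basic} to limit problems on $\HH=\R^N$ or $\HH=\R^N_+$ with the nonlinearity
\begin{equation}\label{def_g}
g(s)=h\,s^q\quad(s\ge0),\qquad g(s)=k\,|s|^q\quad(s<0),
\end{equation}
where now $h,k>0$ are constants. Dirichlet conditions of order $m$ on $\partial\HH$ are always understood. The stationary limit problems are settled by the following result.

\begin{theorem}[Lin; Wei, Xu; Reichel, Weth]\label{elliptic}
Assume \eqref{subcritical}. Every bounded classical solution of the Dirichlet problem for $(-\Delta)^mu=g(u)$ in $\HH$ is zero.
\end{theorem}

Indeed, such a solution is nonnegative by \cite[Theorem 9 and Lemma 15]{RW1}. It then vanishes by \cite{Lin,WX} if $\HH=\R^N$ and by \cite[Theorem 4]{RW1} if $\HH=\R^N_+$. We prove the parabolic counterpart in the same range of exponents.

\begin{theorem}\label{liouville}
Assume \eqref{subcritical}. Every solution of the Dirichlet problem for
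\begin{equation}\label{limit}
u_t+(-\Delta)^mu=g(u)\quad\text{in }\HH\times\R
\end{equation}
is zero. No assumption on the sign or the growth of $u$ is needed.
\end{theorem}

We describe the idea of the proof. The obstacle to localizing the energy identity for \eqref{limit} is the flux term. It contains derivatives of order $2m-1$, whereas the energy controls only $m$ derivatives. We overcome this by converting Theorem~\ref{elliptic} into an inequality for \emph{arbitrary} functions:
\begin{equation}\label{key}
\|u\|_{H^{2m}(B_1\cap\HH)}^2+\int_{B_1\cap\HH}|u|^{2q}\le C\Big(1+\int_{B_2\cap\HH}\big|(-\Delta)^mu-g(u)\big|^2\Big).
\end{equation}
It is essential that the right-hand side is linear in the integral. On each time slice, \eqref{key} bounds both the flux and the local energy $E$ by powers less than one of the dissipation. This gives $E'\le C-c|E|^{1+\mu}$ with $\mu>0$, and hence universal bounds for the energy and the dissipation. Scaling then forces $u_t=0$. For $m=1$ this is a new and short proof of the theorem in \cite{Q2}.

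The plan of estimating $\int|u|^{2q}$ by $\int u_t^2$ goes back to Bidaut-V\'eron \cite{BV}, who used Bochner's formula for this purpose. Our proof of \eqref{key} combines the doubling lemma of \cite{PQS1} with a regularity scale in the spirit of Cheeger and Naber \cite{CN} and a covering argument. Maximal regularity has been derived from Liouville theorems before, for viscous Hamilton--Jacobi equations, by Cirant and Verzini \cite{CV}.

For the odd nonlinearity $|u|^{q-1}u$ a universal bound is impossible, since on bounded domains there are arbitrarily large steady states. We can nevertheless determine the blow-up rate.

\begin{theorem}\label{odd}
Let $m\in\N$, $q>1$ and $(N-2)q<N+2$. Let $\Omega$ be $\R^N$ or a bounded smooth domain, and let $T<\infty$. Suppose that $u$ solves the Dirichlet problem for
\begin{equation}\label{oddeq}
u_t+(-\Delta)^mu=|u|^{q-1}u\quad\text{in }\Omega\times(0,T)
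\end{equation}
and is bounded on $\Omega\times(0,T')$ for every $T'<T$. Then
$$\sup_{0<t<T}(T-t)^{\frac1{q-1}}\|u(\cdot,t)\|_\infty<\infty.$$
\end{theorem}

This is the full subcritical range if $N\le2$ or $m=1$. We do not know whether Theorem~\ref{odd} holds for subcritical $q\ge\frac{N+2}{N-2}$ when $N\ge3$ and $m\ge2$.

In Section~\ref{sec:blowup} we deduce Theorem~\ref{main} and Corollary~\ref{periodic} from the bounded case of Theorem~\ref{liouville}. Inequality \eqref{key} is proved in Section~\ref{sec:elliptic}, and Theorem~\ref{liouville} in Section~\ref{sec:liouville}. Section~\ref{sec:odd} contains the proof of Theorem~\ref{odd}. Two elementary lemmas are collected in the Appendix.

\section{Proof of Theorem \ref{main} -- reduction to the Liouville theorem}\label{sec:blowup}

Throughout this section we assume Theorem~\ref{liouville} for bounded solutions. We put
$$\beta=\frac{2m}{q-1},\qquad\text{so that}\qquad\beta+2m=\beta q.$$
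For $z=(x,t)$ let $Q_R(z)$ be the ball in $\overline\Omega\times\R$ with respect to the metric $\max\{|x-x'|,|t-t'|^{1/2m}\}$. We use the following local estimate from \cite{Sol}.

\begin{theorem}[Solonnikov]\label{linear}
Let $\Omega=\HH$ and $1<p<\infty$. If $v\in W^{2m,1}_p(Q_{2R}(z))$ satisfies the Dirichlet conditions on $Q_{2R}(z)\cap(\partial\HH\times\R)$, then
$$\|v\|_{W^{2m,1}_p(Q_R(z))}\le C\big(\|v_t+Lv\|_{L^p(Q_{2R}(z))}+\|v\|_{L^p(Q_{2R}(z))}\big).$$
Here $C$ depends only on $N,m,p,R$, the bounds and the ellipticity constant of the coefficients, and the modulus of continuity of $a_{ij}$.
\end{theorem}

Our class of operators is invariant under $C^{2m}$-changes of the space variables, so the estimate also applies near a curved boundary. We prove a local form of Theorem~\ref{main}.

\begin{proposition}\label{local}
Under the hypotheses of Theorem~\ref{main} there is $C>0$ with the following property. If $0<R\le1$ and $u$ satisfies the equation and the boundary conditions of \eqref{basic} in $Q_R(z)$, then $|u(z)|\le CR^{-\beta}$.
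\end{proposition}

\begin{proof}
Otherwise there are $u_j$, $z_j$ and $R_j\le1$ with
$$K_j:=\tfrac14R_j|u_j(z_j)|^{1/\beta}\to\infty.$$
We apply Lemma~\ref{doubling} to $\rho=|u_j|^{-1/\beta}$ with $K=K_j$. This yields points $z_j'=(x_j,t_j)$ and numbers $\lambda_j=|u_j(z_j')|^{-1/\beta}\to0$ such that
$$|u_j|\le2^\beta\lambda_j^{-\beta}\qquad\text{on }Q_{K_j\lambda_j}(z_j')\subset Q_{R_j/2}(z_j).$$
Along a subsequence, $a_{il}(z_j')$, $h(z_j')$ and $k(z_j')$ converge. Let $g$ be given by \eqref{def_g} with the limits of $h$ and $k$.

\smallskip\noindent
\underline{Case 1:} $\dist(x_j,\partial\Omega)/\lambda_j\to\infty$ along a subsequence. The functions
$$v_j(y,s)=\lambda_j^\beta u_j(x_j+\lambda_jy,\,t_j+\lambda_j^{2m}s)$$
are bounded by $2^\beta$ on cylinders exhausting $\R^N\times\R$, and $|v_j(0,0)|=1$. They solve equations $\partial_sv_j+L_jv_j=f_j$. The principal coefficients of $L_j$ are equicontinuous and converge locally uniformly to constants, and the other coefficients are $O(\lambda_j)$. By \eqref{asymptotic}, for every $\delta>0$ we have
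$$\big|f(x,t,\zeta)-h(x,t)\zeta_+^q-k(x,t)\zeta_-^q\big|\le\delta|\zeta|^q+C_\delta.$$
Hence $f_j-g(v_j)\to0$ locally uniformly.

By Theorem~\ref{linear}, a subsequence of $v_j$ converges weakly in $W^{2m,1}_{p,loc}$ for all $p<\infty$, and locally uniformly together with the space derivatives of order less than $2m$. After a linear change of the space variables, the limit is a bounded nontrivial solution of \eqref{limit} with $\HH=\R^N$. This is impossible.

\smallskip\noindent
\underline{Case 2:} $\dist(x_j,\partial\Omega)/\lambda_j$ is bounded. If $\Omega$ is bounded, we may assume that $x_j$ converges, and we flatten the boundary near the limit point. We now rescale about the projection of $x_j$ onto the flat boundary. The rescaled functions are bounded on sets exhausting $\overline{\R^N_+}\times\R$ and satisfy the Dirichlet conditions. They have modulus $1$ at a bounded sequence of points. Theorem~\ref{linear} gives convergence up to the boundary. As in Case 1 we obtain a bounded nontrivial solution of \eqref{limit}, this time with $\HH=\R^N_+$, which is again impossible.
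\end{proof}

\noindent{\em Proof of Theorem \ref{main}.}
Apply Proposition~\ref{local} with $R^{2m}=\min\{1,t,T-t\}$. \qed

\medskip\noindent{\em Proof of Corollary \ref{periodic}.}
For large $p$, consider $\partial_t+L$ as a map from the $\omega$-periodic $W^{2m,1}_p$-functions with Dirichlet conditions to the $\omega$-periodic $L^p$-functions. By Theorem~\ref{linear} it has closed range and a finite-dimensional kernel. It can be deformed within our class of operators to the isomorphism $\partial_t+(-\Delta)^m$, so its index is zero. By assumption it is therefore invertible. Its inverse $S$ is compact on the space of continuous periodic functions.

We claim that the solutions $(u,\tau)$ of
\begin{equation}\label{homotopy}
u=S\big(f(\cdot,u)+\tau\big),\qquad\tau\ge0,
\end{equation}
form a bounded set. If not, we rescale a sequence of solutions as in the last proof, about a maximum point of $|u_j|$ and with $\lambda_j^{-\beta}=\max\{\|u_j\|_\infty,\tau_j^{1/q}\}\to\infty$. The limit is a bounded solution of
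$$v_t+(-\Delta)^mv=g(v)+c\quad\text{in }\HH\times\R$$
with $c\ge0$, and either $c=1$ or $v\not\equiv0$. We test with $\eta(x/R,t/R^{2m})$, where $0\le\eta\in C_c^\infty(\HH\times\R)$ and $\eta\not\equiv0$. Since $g\ge0$, this gives $cR^{N+2m}\le CR^N$ for all $R$. So $c=0$, and Theorem~\ref{liouville} yields a contradiction.

In particular \eqref{homotopy} has no solution for large $\tau$. Hence the Leray--Schauder degree of $u\mapsto u-Sf(\cdot,u)$ is $0$ on large balls. It is $1$ on small balls because $f=o(|s|)$. So this map has a nontrivial zero. \qed

\section{A nonlinear elliptic $L^2$-estimate}\label{sec:elliptic}

In this section all functions on $\HH$ are extended by zero, and Sobolev norms over a ball are taken over its intersection with $\HH$.

\begin{theorem}\label{estimate}
Assume \eqref{subcritical}. There is $C=C(N,m,q,h,k)$ with the following property. Let $u\in H^{2m}_{loc}(\overline\HH)$ satisfy the Dirichlet conditions, and put $\varphi=(-\Delta)^mu-g(u)$ in $\HH$. Then for all $x_0\in\overline\HH$,
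$$\|u\|^2_{H^{2m}(B_1(x_0))}+\int_{B_1(x_0)}|u|^{2q}\le C\Big(1+\int_{B_2(x_0)}\varphi^2\Big).$$
\end{theorem}

The relevant scaling exponent is
$$\theta=2q\beta-N=\frac{4mq}{q-1}-N.$$
Condition \eqref{subcritical} says that $\theta>2m$. In particular $\theta>0$, which means that $H^{2m}$ embeds compactly into $L^{2q}$ on bounded Lipschitz domains. We also need the local regularity estimate of Agmon, Douglis and Nirenberg \cite{ADN}. Under Dirichlet conditions, for $1<p<\infty$ and $0<R<R'$,
\begin{equation}\label{adn}
\|u\|_{W^{2m,p}(B_R(x))}\le C\big(\|(-\Delta)^mu\|_{L^p(B_{R'}(x)\cap\HH)}+\|u\|_{L^p(B_{R'}(x))}\big),
\end{equation}
with $C$ independent of $x\in\overline\HH$.

Given $u$, we define for $x\in\overline\HH$
$$r(x)=\max\Big\{r\in(0,1]:\ r^\theta\int_{B_r(x)}|u|^{2q}\le1\Big\}.$$
The expression $r^\theta\int_{B_r(x)}|u|^{2q}$ is continuous and nondecreasing in $r$, and it tends to $0$ as $r\to0$. Hence $r(x)$ is well defined and positive, and the expression equals $1$ at $r=r(x)$ if $r(x)<1$. The inclusion $B_r(x)\subset B_{r+|x-y|}(y)$ shows that
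\begin{equation}\label{lip}
|r(x)-r(y)|\le|x-y|.
\end{equation}
The next lemma says that $u$ can be large on a small scale only if $\varphi$ is large nearby.

\begin{lemma}\label{defect}
There is $K=K(N,m,q,h,k)\ge1$ such that, for all $u$ as in Theorem~\ref{estimate} and all $x$ with $r(x)<1$,
$$r(x)^{-\theta}\le K\int_{B_{2Kr(x)}(x)}\varphi^2.$$
\end{lemma}

\begin{proof}
Suppose that for every $j\in\N$ the assertion with $K=j$ fails for some $u_j$ and $x_j$. By Lemma~\ref{doubling} there is $x_j'\in\overline\HH$ such that $r_j:=r(x_j')\le r(x_j)<1$ and
$$r\ge r_j/2\quad\text{on }B_{jr_j}(x_j')\cap\overline\HH\subset B_{2jr(x_j)}(x_j).$$
Put $v_j(y)=r_j^\beta u_j(x_j'+r_jy)$ and $\HH_j=(\HH-x_j')/r_j$. Then
\begin{gather}
\int_{B_1}|v_j|^{2q}=1,\qquad\int_{B_{1/2}(y)}|v_j|^{2q}\le2^\theta\quad\text{for }y\in B_j\cap\overline{\HH_j},\label{norm}\\
\int_{B_j\cap\HH_j}\big|(-\Delta)^mv_j-g(v_j)\big|^2=r_j^\theta\int_{B_{jr_j}(x_j')}\varphi_j^2\le\frac1j.\nonumber
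\end{gather}
Along a subsequence, either $\HH_j$ exhausts $\R^N$, or $\HH_j=\R^N_+$ after a convergent sequence of translations. By \eqref{adn} with $p=2$, the $v_j$ are bounded in $H^{2m}$ on bounded sets. A subsequence therefore converges weakly in $H^{2m}_{loc}$ and strongly in $L^{2q}_{loc}$, up to the boundary. The limit $v$ solves the Dirichlet problem for $(-\Delta)^mv=g(v)$ in $\R^N$ or $\R^N_+$. By \eqref{norm}, $v\not\equiv0$, and the $L^{2q}$-norms of $v$ on unit balls are uniformly bounded.

Since $\theta>0$, we can fix $\delta$ with $0<\delta<\frac{2m}N-\frac{q-1}{2q}$. Suppose that $v$ is uniformly locally in $L^s$ for some $s\in[2q,\infty)$. Then \eqref{adn} with $p=s/q$ and Sobolev's inequality show that $v$ is uniformly locally in $L^{s'}$, where $1/s'=\max\{0,1/s-\delta\}$. After finitely many steps we find that $v$ is bounded. By Schauder theory it is a classical solution. This contradicts Theorem~\ref{elliptic}.
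\end{proof}

\noindent{\em Proof of Theorem \ref{estimate}.}
Balls without an indicated center are centered at $x_0$. We first show that
\begin{equation}\label{scale}
\int_{B_{3/2}\cap\HH}r(x)^{-N-\theta}\,dx\le C\Big(1+\int_{B_2}\varphi^2\Big).
\end{equation}
The integrand is bounded by a constant outside the compact set
$$A=\Big\{x\in\overline{B_{3/2}}\cap\overline\HH:\ r(x)\le\frac1{4K}\Big\}.$$
For $x\in A$ consider the open ball $B(x)=B_{2Kr(x)}(x)\subset B_2$. We select disjoint balls from this family, \emph{starting with the smallest}. Let $x_1$ minimize $r$ on $A$. Let $x_{i+1}$ minimize $r$ on the compact set of those $x\in A$ for which $B(x)$ is disjoint from $B(x_1),\ldots,B(x_i)$. The radii are bounded below, so the process ends after finitely many steps. With $r_i=r(x_i)$, Lemma~\ref{defect} gives
\begin{equation}\label{sum}
\sum_ir_i^{-\theta}\le K\sum_i\int_{B(x_i)}\varphi^2\le K\int_{B_2}\varphi^2.
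\end{equation}

Given $x\in A$, let $i$ be the first index such that $B(x)$ meets $B(x_i)$. Then $x$ was a competitor when $x_i$ was chosen. Hence $r_i\le r(x)$ and $|x-x_i|\le4Kr(x)$. It follows that
$$r(x)^{-N-\theta}\le C\sum_i\big(r_i+|x-x_i|\big)^{-N-\theta}\qquad\text{for }x\in A.$$
Since $\theta>0$, the integral of the $i$-th term over $\R^N$ is a constant multiple of $r_i^{-\theta}$. Thus \eqref{scale} follows from \eqref{sum}.

Next let $y\in B_{5/4}\cap\HH$. The points $x\in\HH$ with $|x-y|<r(y)/4$ lie in $B_{3/2}$ and form a set of measure at least $c\,r(y)^N$. By \eqref{lip} they satisfy $|x-y|<r(x)\le2r(y)$. Fubini's theorem and the definition of $r$ now give
$$\int_{B_{5/4}}|u|^{2q}\le C\int_{B_{3/2}\cap\HH}r(x)^{-N}\int_{B_{r(x)}(x)}|u|^{2q}\,dy\,dx\le C\int_{B_{3/2}\cap\HH}r(x)^{-N-\theta}\,dx.$$
Together with \eqref{scale} this bounds $\int_{B_{5/4}}|u|^{2q}$ as required. The $H^{2m}$-bound follows from \eqref{adn} with $p=2$, because $(-\Delta)^mu=g(u)+\varphi$ and $u^2\le1+|u|^{2q}$. \qed

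\section{Proof of the parabolic Liouville theorem}\label{sec:liouville}

Let $u$ be a bounded solution of \eqref{limit}. By Theorem~\ref{linear} and Schauder estimates \cite{Sol}, $u_t$ and the space derivatives of $u$ up to order $2m$ are bounded and continuous. Since $g\in C^1$, we can apply Theorem~\ref{linear} to difference quotients in $t$. Hence $u_t$ has bounded continuous space derivatives up to order $2m-1$ and satisfies the Dirichlet conditions.

We write $\nabla^ju$ for the tensor of all space derivatives of order $j$, and $G(s)=\int_0^sg$. For a positive integrable weight $w$ we put $\|v\|_w^2=\int_\HH w|v|^2$ and
$$E(t)=\int_\HH w\Big(\frac12|\nabla^mu|^2-G(u)\Big),\qquad D(t)=\|u_t\|_w^2.$$
Assume that $|\nabla^jw|\le Cw$ for $j\le m$. We differentiate $E$ and integrate by parts $m$ times. There are no boundary terms, because $u_t$ satisfies the Dirichlet conditions. We obtain $E\in C^1(\R)$ and
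\begin{equation}\label{flux}
E'\le-D+C\sum_{j=1}^m\int_\HH|\nabla^jw|\,|\nabla^{2m-j}u|\,|u_t|.
\end{equation}
In the rest of this section $w(x)=\exp(-\sqrt{1+|x|^2})$.

\begin{proposition}\label{dissipation}
There is $C=C(N,m,q,h,k)$ such that every bounded solution of \eqref{limit} satisfies
$$\sup_{t\in\R}|E(t)|+\int_{-1}^1D(t)\,dt\le C.$$
\end{proposition}

\begin{proof}
No constant in this proof depends on $u$. For fixed $t$ we apply Theorem~\ref{estimate} to $u(\cdot,t)$, for which $\varphi=-u_t$. We multiply the estimate by $w(x_0)$ and integrate over $x_0\in\HH$. The values of $w$ at points of distance at most $2$ are comparable, so
\begin{equation}\label{weighted}
\sum_{j=0}^{2m}\|\nabla^ju\|_w^2+\int_\HH w|u|^{2q}\le C(1+D).
\end{equation}
By H\"older's inequality,
$$\|u\|_w^2\le C(1+D)^{1/q},\qquad\int_\HH w|u|^{q+1}\le C(1+D)^{\frac{q+1}{2q}}.$$
On the sets $B_1(x_0)\cap\HH$ with $x_0\in\HH$, the interpolation inequality
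$$\|\nabla^ju\|_{L^2}\le C\|u\|_{H^{2m}}^{j/2m}\|u\|_{L^2}^{1-j/2m}$$
holds with a uniform constant. We square it, integrate against $w(x_0)$, and use H\"older's inequality and \eqref{weighted}. The result is
$$\|\nabla^ju\|_w^2\le C(1+D)^{\gamma_j},\qquad\gamma_j=\frac j{2m}+\frac1q\Big(1-\frac j{2m}\Big).$$
Here $\gamma_j<1$ for $j<2m$, and $\gamma_m=\frac{q+1}{2q}$. Therefore \eqref{flux} and Young's inequality give
\begin{equation}\label{two}
E'\le-\frac12D+C,\qquad|E|\le C(1+D)^{\frac{q+1}{2q}}.
\end{equation}
Combining these two inequalities, we find
$$E'\le C-c|E|^{\frac{2q}{q+1}}\quad\text{on }\R.$$
The function $t\mapsto-E(-t)$ satisfies the same inequality. Since $\frac{2q}{q+1}>1$, Lemma~\ref{ode} applied to the translates of both functions yields $|E|\le C$ on $\R$. It remains to integrate the first inequality in \eqref{two} over $(-1,1)$.
\end{proof}

\noindent{\em Proof of Theorem \ref{liouville}.}
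If $u$ solves \eqref{limit}, then so does
$$u_R(x,t)=R^\beta u(Rx,R^{2m}t)\qquad\text{for every }R>0.$$
Suppose first that $u$ is bounded. Proposition~\ref{dissipation} applied to $u_R$ gives
$$\int_{-R^{2m}}^{R^{2m}}\int_{B_R\cap\HH}u_t^2=R^{2m-\theta}\int_{-1}^1\int_{B_1\cap\HH}|\partial_tu_R|^2\le CR^{2m-\theta}.$$
Since $\theta>2m$, letting $R\to\infty$ shows that $u_t\equiv0$. Hence $u\equiv0$ by Theorem~\ref{elliptic}.

This proves the bounded case, and with it the results of Section~\ref{sec:blowup}. If $u$ is an arbitrary solution, then Proposition~\ref{local} shows that $|u_R|\le C$ on $\HH\times\R$, with $C$ independent of $R$. Thus $|u|\le CR^{-\beta}$ for all $R$, and $u\equiv0$. \qed

\section{The odd nonlinearity}\label{sec:odd}

We now prove Theorem~\ref{odd}. Theorem~\ref{estimate} is not available here. Instead we rescale the solution so that it is bounded, and control the flux by this bound. The energy can then be localized on balls of radius proportional to the square root of the time interval, as for a second-order equation. This is the origin of the exponent $\frac{N+2}{N-2}$. The use of weighted energies and of their lower bounds follows Giga and Kohn \cite{GK}, but we need no exact monotonicity.

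Put
$$\sigma=\frac{q+1}{q-1},\qquad\gamma=\frac{q+1}{2q}=\frac\sigma{\sigma+1},\qquad\mu=\sigma-\frac N2,\qquad\eps=\frac\mu4.$$
The hypothesis on $q$ means that $\mu>0$. Let $\Omega'=(\Omega-x_*)/\lambda$, where $x_*\in\Omega$ and $\lambda>0$ is small in terms of $\Omega$. Let $v$ solve the Dirichlet problem for \eqref{oddeq} on $\Omega'\times[-S,0]$, with the regularity described at the beginning of Section~\ref{sec:liouville}, and assume that
\begin{equation}\label{amplitude}
|v|^{q-1}\le2.
\end{equation}
We extend $v$ by zero. The constants below do not depend on $v$, $S$, $x_*$ or $\lambda$. For a weight $w$ on $\R^N$ we set
\begin{gather*}
A=\int w|\nabla^mv|^2,\qquad P=\int w|v|^{q+1},\qquad D=\int wv_t^2,\qquad V=\int w,\\
E_w=\frac A2-\frac P{q+1}.
\end{gather*}

\begin{lemma}\label{energy}
For every $b\ge1$ there are $K,C\ge1$ with the following property. Let $1\le s\le S$, and let $w>0$ be a smooth integrable function of $x$ with
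\begin{equation}\label{admissible}
|\nabla^jw|\le b\,(K\sqrt s)^{-j}w\qquad\text{for }1\le j\le m.
\end{equation}
Then on $[-S,0]$,
\begin{align}
A+P&\le C\big((E_w)_++sD+s^{-\sigma}V\big),\label{coercive}\\
E_w'&\le-\frac14D+\frac\eps s(E_w)_++s^{-\sigma-1}V.\label{decay}
\end{align}
Moreover,
\begin{equation}\label{lower}
E_w(-s)\ge-Cs^{-\sigma}V.
\end{equation}
\end{lemma}

\begin{proof}
We take $K\ge b$. Then the values of $w$ are comparable on balls of radius $4\sqrt s$. The constants in this proof may depend on $b$, but not on $K$.

Multiplying the equation by $wv$ and integrating by parts gives
$$|A-P|\le D^{1/2}\|v\|_w+CA^{1/2}\sum_{j=1}^m(K\sqrt s)^{-j}\|\nabla^{m-j}v\|_w.$$
The extended function $v$ belongs to $H^m_{loc}(\R^N)$. Interpolation on balls of radius $\ell=s^{1/2m}\le\sqrt s$ therefore yields
$$\ell^{-j}\|\nabla^{m-j}v\|_w\le C\big(A^{1/2}+s^{-1/2}\|v\|_w\big).$$
By the inequalities of H\"older and Young we have, for any $\delta>0$,
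$$s^{-1}\|v\|_w^2\le P+s^{-\sigma}V,\qquad D^{1/2}\|v\|_w\le\delta P+C_\delta D^\gamma V^{1-\gamma}.$$
Thus
$$|A-P|\le\Big(\delta+\frac CK\Big)\big(A+P+s^{-\sigma}V\big)+C_\delta D^\gamma V^{1-\gamma}.$$
On the other hand, $E_w=\frac{q-1}{2(q+1)}P+\frac12(A-P)$, so $A+P\le C((E_w)_++|A-P|)$. For small $\delta$ and large $K$ we conclude that
\begin{equation}\label{sharp}
A+P\le C\big((E_w)_++D^\gamma V^{1-\gamma}+s^{-\sigma}V\big).
\end{equation}
Since $D^\gamma V^{1-\gamma}\le sD+s^{-\sigma}V$, this proves \eqref{coercive}.

Next, for all $x\in\Omega'$,
$$\sum_{j=m}^{2m}\|\nabla^jv\|_{L^2(B_1(x)\cap\Omega')}\le C\big(\|(-\Delta)^mv\|_{L^2(B_4(x)\cap\Omega')}+\|\nabla^mv\|_{L^2(B_4(x))}\big).$$
If $B_2(x)\subset\Omega'$, this follows from the interior estimate \eqref{adn} and Poincar\'e's inequality, after subtracting a polynomial of degree $m-1$. Otherwise $v$ vanishes on a ball of radius $1/2$ in $B_4(x)$, because $\lambda$ is small. Then we combine Poincar\'e's inequality for $v$ itself with the boundary version of \eqref{adn}, which is uniform in $\lambda$.

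We square the last estimate and integrate against $w(x)$. By \eqref{amplitude} we have $|v|^{2q}\le2|v|^{q+1}$, and hence
$$\sum_{j=m}^{2m}\int_{\Omega'}w|\nabla^jv|^2\le C(D+A+P).$$
Inequality \eqref{flux} holds for $v$ as well, so
$$E_w'\le-\frac34D+\frac C{K^2s}(D+A+P).$$
For large $K$, \eqref{decay} now follows from \eqref{coercive}.

Finally, for $0\le\tau\le1$ put
$$e(\tau)=\frac{s^\sigma}V\,E_w(-s+s\tau),\qquad d(\tau)=\frac{s^{\sigma+1}}V\,D(-s+s\tau).$$
Where $e\le0$, we have $e'\le1-d/4$ by \eqref{decay}, and $|e|\le s^\sigma P/V\le C(1+d^\gamma)$ by \eqref{sharp}. So $e'\le C-c|e|^{1/\gamma}$ wherever $e\le0$. Lemma~\ref{ode} gives $e(0)\ge-C$, which is \eqref{lower}.
\end{proof}

\begin{proposition}\label{smallness}
Suppose in addition that $|\nabla^mv(\cdot,-S)|^2\le C_0S^{-\sigma}$. Then for $1\le R\le S/4$,
$$\int_{-4R}^{-R}\int_{B_{\sqrt R}}\Big(v_t^2+\frac1R|v|^{q+1}\Big)\le CR^{-\mu},$$
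where $C$ depends only on $N,m,q,\Omega$ and $C_0$.
\end{proposition}

\begin{proof}
For $s=-t\in[1,S]$ and $y=x/(K\sqrt s)$ define
$$w=s^\eps(1+|y|^2)^{-\frac{N+1}2},\qquad\tilde w=s\,\partial_sw=\Big(\eps+\frac{N+1}2\,\frac{|y|^2}{1+|y|^2}\Big)w.$$
The factor $s^\eps$ makes $\tilde w$ comparable to $w$. Consequently both weights satisfy \eqref{admissible} with a number $b$ depending only on $N,m,q$. We choose $K$ for this $b$ according to Lemma~\ref{energy}. The integrals of $w$ and $\tilde w$ are at most $Cs^{\eps+N/2}$.

Let $\cE(t)$ be the energy of $v(\cdot,t)$ with the weight $w(\cdot,t)$. Its derivative is the derivative with frozen weight, minus $s^{-1}E_{\tilde w}(t)$. We use \eqref{decay} for $w$ and \eqref{lower} for $\tilde w$, and obtain
\begin{equation}\label{quasi}
\cE'\le-\frac14D+\frac\eps s\,\cE_++Cs^{\eps-\mu-1}.
\end{equation}
Hence $\frac d{dt}(s^\eps\cE_+)\le Cs^{2\eps-\mu-1}$ almost everywhere. By assumption, $S^\eps\cE_+(-S)\le CS^{2\eps-\mu}$. Since $2\eps<\mu$, integration gives $\cE_+\le Cs^{\eps-\mu}$. Together with \eqref{lower} for $w$ this shows that
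$$|\cE(-s)|\le Cs^{\eps-\mu}\qquad\text{for }1\le s\le S.$$
Now \eqref{quasi} and then \eqref{coercive} yield
$$\int_{-4R}^{-R}\Big(D+\frac PR\Big)\,dt\le CR^{\eps-\mu}.$$
The claim follows because $w\ge cR^\eps$ on $B_{\sqrt R}\times(-4R,-R)$.
\end{proof}

\noindent{\em Proof of Theorem \ref{odd}.}
After shifting the initial time, we may assume that $u$ has the regularity stated in Section~\ref{sec:liouville} on $\overline\Omega\times[0,T']$ for each $T'<T$. Suppose that the assertion is false, and let $T_j\uparrow T$. Then
$$M_j:=\max_{0\le t\le T_j}(T_j-t)\|u(\cdot,t)\|_\infty^{q-1}\to\infty.$$
Let the maximum be attained at $t_j$, and put $\lambda_j=\|u(\cdot,t_j)\|_\infty^{-1/\beta}$. Then $\lambda_j\to0$ and $t_j\to T$. Choose $x_j$ with $|u(x_j,t_j)|\ge\frac12\lambda_j^{-\beta}$, and define
$$v_j(x,t)=\lambda_j^\beta u(x_j+\lambda_jx,\,t_j+\lambda_j^{2m}t),\qquad S_j=t_j\lambda_j^{-2m}\to\infty.$$
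By the choice of $t_j$ we have $|v_j|^{q-1}\le2$ for $-S_j\le t\le M_j/2$, and $|v_j(0,0)|\ge\frac12$. Since $2\beta+2m=2m\sigma$, we also have
$$|\nabla^mv_j(\cdot,-S_j)|^2\le\lambda_j^{2m\sigma}\|\nabla^mu(\cdot,0)\|_\infty^2\le CS_j^{-\sigma}.$$
Fix $R\ge1$. For large $j$, Proposition~\ref{smallness} applies to $v_j(\cdot,\cdot+2R)$, with $C_0$ independent of $R$ and $j$. Thus
\begin{equation}\label{final}
\int_{-R}^R\int_{B_{\sqrt R}}\Big(|\partial_tv_j|^2+\frac1R|v_j|^{q+1}\Big)\le CR^{-\mu}.
\end{equation}
By Theorem~\ref{linear}, the functions $v_j$, extended by zero, are locally equicontinuous on $\R^N\times\R$. A subsequence converges locally uniformly to a function $v$ with $|v(0,0)|\ge\frac12$. By lower semicontinuity, $v$ satisfies \eqref{final} for every $R\ge1$. Letting $R\to\infty$ shows first that $v$ is independent of $t$. Then \eqref{final} gives $\int_{B_{\sqrt R}}|v|^{q+1}\le CR^{-\mu}$, and so $v\equiv0$. This is a contradiction. \qed

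\section{Appendix}

The first lemma is a form of the doubling lemma of Pol\'a\v cik, Quittner and Souplet \cite{PQS1}.

\begin{lemma}\label{doubling}
Let $z$ be a point of a metric space, and let $K>0$. Let $\rho$ be a function with values in $(0,\infty]$ such that $\rho(z)<\infty$ and $\rho$ has a positive infimum on $B_{2K\rho(z)}(z)$. Then there is $z'$ with $\rho(z')\le\rho(z)$ such that
$$B_{K\rho(z')}(z')\subset B_{2K\rho(z)}(z)\qquad\text{and}\qquad\rho\ge\tfrac12\rho(z')\ \text{ on }B_{K\rho(z')}(z').$$
\end{lemma}

\begin{proof}
Put $z_0=z$. As long as it is possible, choose $z_{i+1}\in B_{K\rho(z_i)}(z_i)$ with $\rho(z_{i+1})<\frac12\rho(z_i)$. Since $\sum_i\rho(z_i)\le2\rho(z)$, all these balls lie in $B_{2K\rho(z)}(z)$. There $\rho$ is bounded away from zero, so the process stops. Let $z'$ be the last point.
\end{proof}

\begin{lemma}\label{ode}
Let $a,c,C>0$. Suppose that $e\in C^1([0,1])$ satisfies $e'\le C-c|e|^{1+a}$ wherever $e\le0$. Then $e(0)\ge-M$, where $M$ depends only on $a,c,C$.
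\end{lemma}

\begin{proof}
Choose $M$ with $cM^{1+a}\ge2C$ and $acM^a\ge2$. Suppose that $e(0)<-M$. Then $y=-e$ is increasing and satisfies $y'\ge\frac c2y^{1+a}$ on $[0,1]$. Hence $y(1)^{-a}\le y(0)^{-a}-\frac{ac}2<0$, which is absurd.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. I, Comm. Pure Appl. Math. 12 (1959), 623--727.

\bibitem{BV} M.-F. Bidaut-V\'eron, Initial blow-up for the solutions of a semilinear parabolic equation with source term, in: \'Equations aux d\'eriv\'ees partielles et applications, Gauthier-Villars, Paris, 1998, 189--198.

\bibitem{BGW} C. J. Budd, V. A. Galaktionov, J. F. Williams, Self-similar blow-up in higher-order semilinear parabolic equations, SIAM J. Appl. Math. 64 (2004), 1775--1809.

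\bibitem{CN} J. Cheeger, A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, Comm. Pure Appl. Math. 66 (2013), 965--990.

\bibitem{CV} M. Cirant, G. Verzini, Local H\"older and maximal regularity of solutions of elliptic equations with superquadratic gradient terms, Adv. Math. 409 (2022), 108700.

\bibitem{Gal} V. A. Galaktionov, Five types of blow-up in a semilinear fourth-order reaction-diffusion equation: an analytic-numerical approach, Nonlinearity 22 (2009), 1695--1741.

\bibitem{GP} V. A. Galaktionov, S. I. Pohozaev, Existence and blow-up for higher-order semilinear parabolic equations: majorizing order-preserving operators, Indiana Univ. Math. J. 51 (2002), 1321--1338.

\bibitem{GNZ} T.-E. Ghoul, V. T. Nguyen, H. Zaag, Construction of type I blowup solutions for a higher order semilinear parabolic equation, Adv. Nonlinear Anal. 9 (2020), 388--412.

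\bibitem{GS} B. Gidas, J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, Comm. Partial Differential Equations 6 (1981), 883--901.

\bibitem{GK} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987), 1--40.

\bibitem{GMS1} Y. Giga, S. Matsui, S. Sasayama, Blow up rate for semilinear heat equations with subcritical nonlinearity, Indiana Univ. Math. J. 53 (2004), 483--514.

\bibitem{GMS2} Y. Giga, S. Matsui, S. Sasayama, On blow-up rate for sign-changing solutions in a convex domain, Math. Methods Appl. Sci. 27 (2004), 1771--1782.

\bibitem{Lin} C.-S. Lin, A classification of solutions of a conformally invariant fourth order equation in $\R^n$, Comment. Math. Helv. 73 (1998), 206--231.

\bibitem{MTZ} H. Miura, J. Takahashi, E. Zhanpeisov, Blow-up rate for the subcritical semilinear heat equation in non-convex domains, preprint, 2025.

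\bibitem{NNPY} Q. A. Ng\^o, V. H. Nguyen, Q. H. Phan, D. Ye, Exhaustive existence and non-existence results for some prototype polyharmonic equations in the whole space, arXiv:1802.05956.

\bibitem{PX} H. Pan, R. Xing, Blow-up rates for higher-order semilinear parabolic equations and systems and some Fujita-type theorems, J. Math. Anal. Appl. 339 (2008), 248--258.

\bibitem{PQS1} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. I: Elliptic equations and systems, Duke Math. J. 139 (2007), 555--579.

\bibitem{PQS2} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. II: Parabolic equations, Indiana Univ. Math. J. 56 (2007), 879--908.

\bibitem{Q1} P. Quittner, Liouville theorems for scaling invariant superlinear parabolic problems with gradient structure, Math. Ann. 364 (2016), 269--292.

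\bibitem{Q2} P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, Duke Math. J. 170 (2021), 1113--1136.

\bibitem{RW1} W. Reichel, T. Weth, A priori bounds and a Liouville theorem on a half-space for higher-order elliptic Dirichlet problems, Math. Z. 261 (2009), 805--827; numbering as in arXiv:0709.2821.

\bibitem{RW2} W. Reichel, T. Weth, Existence of solutions to nonlinear, subcritical higher order elliptic Dirichlet problems, J. Differential Equations 248 (2010), 1866--1878.

\bibitem{Sol} V. A. Solonnikov, On boundary value problems for linear parabolic systems of differential equations of general form, Trudy Mat. Inst. Steklov. 83 (1965), 3--163.

\bibitem{WX} J. Wei, X. Xu, Classification of solutions of higher order conformally invariant equations, Math. Ann. 313 (1999), 207--228.

\end{thebibliography}

\end{document}
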